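\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\iv}{\mathrm{iv}}

\begin{document}
\title{\bf Navier-Stokes equations driven by space-time white noise in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

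We consider the Navier-Stokes (N-S) equation with Gaussian forcing of critical scaling: space-time white noise $\xi$ in dimension four, and $|\nabla|^{1/2}\xi$ in dimension three. The theories of singular SPDEs do not apply to these equations, and no invariant measure is known explicitly. We mollify the noise at scale $\eps$ and give it the intensity $\sigma/\sqrt{\log(1/\eps)}$, where $\sigma$ is small but independent of $\eps$. We prove that the solutions converge to the solution of the deterministic N-S equation with the larger viscosity $(1+c_d\sigma^2)^{1/3}$, for as long as the latter is smooth. The fluctuations around the state of rest converge to the stochastic Stokes equation with the same viscosity. This confirms, in the weak coupling regime, the renormalisation group prediction of Forster, Nelson and Stephen, including its constant.

\vspace{1mm}
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 60H17, 35Q30, 76F30}

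\noindent{\footnotesize{\bf Keywords}: stochastic Navier-Stokes equation, space-time white noise, critical dimension, renormalisation group, eddy viscosity}

\section{Introduction}

The subject of this paper is the randomly stirred N-S equation on $\T^d=(\R/2\pi\mathbb Z)^d$, $d\in\{3,4\}$:
\begin{equation}\label{NS}
\partial_tu=\Delta u-P\dv(u\otimes u)+g\,|\nabla|^{(4-d)/2}P\xi .
\end{equation}
Here $u$ is the velocity, $P$ is the Leray projection onto divergence free fields with zero mean, $\xi$ is a vector of independent space-time white noises, and $g>0$. For $d=4$ the force is space-time white noise itself. In both dimensions the rescaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ leaves $g$ unchanged, so that the equation is \emph{critical}. The solution of its linear part has H\"older-Besov regularity $\cC^{-1-\kappa}$ for every $\kappa>0$.

For white noise the dimensions two and three are subcritical. Da Prato and Debussche \cite{DD02} solved the two dimensional equation. Zhu and Zhu \cite{ZZ15} constructed local solutions in three dimensions by regularity structures \cite{Hai14} and by paracontrolled distributions \cite{GIP15}, and found that the equation needs no renormalisation. Global results include \cite{HR24,HZ24,HZZ23}. All this work uses that the nonlinearity is smaller by a positive power of the scale at small scales. That power is zero for \eqref{NS}.

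What should happen at criticality was predicted by Forster, Nelson and Stephen \cite{FNS77}; see also \cite{DM79,YO86}. Each octave of wave numbers adds an eddy viscosity of order $g^2/\nu^2$ to the current viscosity $\nu$, while the nonlinearity and the noise remain unchanged. With a cut-off at scale $\eps$ one therefore expects $\nu^3\approx1+c_dg^2\log(1/\eps)$ at large scales.

Rigorous results on critical nonlinear SPDEs have mostly rested on a special structure. This is the Cole-Hopf transform for the KPZ equation \cite{CD20,CSZ20}, a martingale structure in \cite{DG22}, and the maximum principle in \cite{GRZ23}. It is an explicit Gaussian invariant measure for the anisotropic KPZ and Burgers equations \cite{CET23,CGT24}, and also for the Landau-Lifshitz-Navier-Stokes equation \cite{CK24,KRYZ25}, which is the closest earlier work on fluids. Multiscale methods are available for linear critical problems such as \cite{ABK24}. Equation \eqref{NS} is a nonlinear system out of equilibrium and has none of these structures. We know of no earlier convergence result for it.

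Our aim is to prove the prediction when $g^2\log(1/\eps)$ is a fixed small constant. The main difficulty is that no finite expansion can succeed. The stress $u\otimes u$ has size $g^2\eps^{-2}$, whereas each order of perturbation theory gains at best a power of $1/\log(1/\eps)$. The cancellations in the stress must therefore be established to all orders at once.

The idea of the proof is as follows. We integrate out one range of scales after another, as in the renormalisation group approach to subcritical SPDEs of Kupiainen \cite{Kup16} and Duch \cite{Duc25}. We do not expand the resulting effective stress. Instead we control it as a holomorphic functional of the large scale velocity, in the spirit of \cite{GK85}, and split it into its mean and its fluctuation. The mean is controlled by symmetry, which leaves only the viscosity and the coefficient of the nonlinearity free to drift. The fluctuation is controlled by its sensitivity to the noise and by Gaussian concentration. This division of labour comes from stochastic homogenisation and was brought to subcritical SPDEs in \cite{LOTT24}. It works at criticality because the sensitivity obeys a deterministic linear estimate in $L^2$, in which averaging gains more than scaling loses. Concentration then excludes large fields at all scales and positions simultaneously.

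Let $f$ be a smooth radial function with compact support and $f(0)=1$. Put
\[
g=\frac{\sigma}{\sqrt{\log(1/\eps)}},\qquad c_3=\frac{3}{20\pi^2},\qquad c_4=\frac{3}{64\pi^2},
\]
and let $u_\eps$ be the maximal smooth-in-space solution of \eqref{NS} with $\xi$ replaced by $f(\eps D)\xi$. The nonlinearity is not regularised. We can now state our main result.

\begin{theorem}\label{main}
There is $\sigma_0>0$, depending only on $d$ and $f$, such that the following holds for $0<\sigma\le\sigma_0$ and $\kappa>0$, with
\[
\nu=(1+c_d\sigma^2)^{1/3}.
\]
\begin{itemize}
\item[(i)] Let $\bar u$ be a smooth, divergence free, mean zero solution on $[0,T]$, of any size, of
\[
\partial_t\bar u=\nu\Delta\bar u-P\dv(\bar u\otimes\bar u),
\]
and let $u_\eps(0)=\bar u(0)$. Then $u_\eps$ exists on $[0,T]$ with probability tending to one as $\eps\to0$, and $u_\eps\to\bar u$ in probability in $C([0,T];\cC^{-1-\kappa})$.
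\item[(ii)] Let $T>0$ and $u_\eps(0)=gv_0$, with $v_0$ smooth and $Pv_0=v_0$. Then $u_\eps$ exists on $[0,T]$ with probability tending to one, and $u_\eps/g$ converges in probability in $C([0,T];\cC^{-1-\kappa})$ to the solution of
\[
\partial_tv=\nu\Delta v+|\nabla|^{(4-d)/2}P\xi,\qquad v(0)=v_0 .
\]
\end{itemize}
\end{theorem}

\begin{remark}
i) The noise disappears in (i), yet the limit does not solve the N-S equation with the original viscosity. This contrasts with the subcritical result of \cite{ZZ15}. The formula for $\nu$ is exact in $\sigma$, and does not depend on $f$.

ii) Smallness of $\sigma$ is used to exclude large fields. We do not treat large $\sigma$, nor the conjectured growth $(\log(1/\eps))^{1/3}$ of the viscosity at fixed $g$.
\end{remark}

The rest of the paper is arranged as follows. In Section 2 we construct the effective stress and bound it uniformly over all scales. In Section 3 we determine the renormalisation of the viscosity and prove Theorem \ref{main}. The Appendix contains the computation of $c_d$.

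\section{N-S equation by multiscale analysis}

\subsection{Preliminary on local norms}

We fix $\gamma=3/5$ and $\gamma'=2/3$, so that $1/2<\gamma<\gamma'<d/4$. The letter $\beta$ stands for either exponent. We choose, in this order, $L$ large, $\rho$ small and $\sigma_0$ small; then $\eps$ is taken small. Constants $C,c$ depend only on $d$ and $f$, and $C_L$ may also depend on $L$. In this section the constants in $\lesssim$ may depend in addition on $\rho$ and on a moment exponent $q$. The horizon $T$ only affects how small $\eps$ must be.

Put $\ell_j=\eps L^j$ and $J=\max\{j:\ell_j\le1\}$, so that $Jg^2\log L\to\sigma^2$. All fields are defined on $\R^{1+d}$ and may be complex. For $z=(t,x)$ let
\[
|z|=|t|^{1/2}+|x|,\qquad Q_j(z)=[t-\ell_j^2,t+\ell_j^2]\times B(x,\ell_j),\qquad w_j(z,y)=e^{(|z-y|/\ell_j)^{1/2}} .
\]
We write $Q_j^*(z)$ for the cell with $\ell_j$ replaced by $2\ell_j$.

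For a velocity field $\varphi$ and $j\ge1$ set
\[
|\varphi|_{j,z}=\max_{|\alpha|\le2}\ell_j^{1+|\alpha|}\Big(\sup_{Q_j(z)}|\partial_x^\alpha\varphi|+\ell_j^{2\gamma}[\partial_x^\alpha\varphi]_{\gamma,Q_j(z)}\Big),
\]
where $[\cdot]_\gamma$ is the H\"older seminorm in time. For a stress, that is a locally bounded symmetric matrix field $F$, set
\[
\langle F;I,\eta\rangle_{j,z}=\int_I\!\int F(s,y)\,\ell_j^{-d}\eta\Big(\frac{y-x}{\ell_j}\Big)dy\,ds,\qquad
[F]^\beta_{j,z}=\sup_{I,\eta}\Big(\frac{\ell_j^2}{|I|}\Big)^{\beta}|\langle F;I,\eta\rangle_{j,z}| .
\]
Here $I$ ranges over the subintervals of $[t-\ell_j^2,t+\ell_j^2]$, and $\eta$ over the functions supported in the unit ball with $\|\eta\|_{C^3}\le1$. For $j=0$ we use instead $|\varphi|_{0,z}=\ell_0\sup_{Q_0(z)}|\varphi|$ and $[F]^\beta_{0,z}=\ell_0^2\sup_{Q_0(z)}|F|$. Finally let
\[
\|\varphi\|_j=\sup_z|\varphi|_{j,z},\qquad\|\varphi\|_{j,z}=\sup_yw_j(z,y)^{-1}|\varphi|_{j,y}.
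\]
We have $[F]^\gamma_{j,z}\le C[F]^{\gamma'}_{j,z}$, and $|\varphi|_{i,z}\le(\ell_i/\ell_j)|\varphi|_{j,z}$ for $i\le j$. By a partition of unity, each local norm at $z$ is at most $C$ times its root mean square over $Q_j^*(z)$. It is also at most $C$ times its maximum over the neighbouring points of a lattice with mesh comparable to $(\ell_j^2,\ell_j)$. We use these facts freely.

\begin{lemma}\label{scale}
Let $i<j$ and $r=\ell_i/\ell_j$. Then
\begin{align}
[F]^\beta_{j,z}&\le C\sup_{y\in Q^*_j(z)}\big(r^{-2}[F]^\gamma_{i,y}+r^{-2\beta}[F]^\beta_{i,y}\big),\label{sc1}\\
[F]^{\gamma'}_{j,z}&\le Cr^{1/6}\Big(\ell_i^{-d-2}\int_{Q_j^*(z)}\big([F]^{\gamma'}_{i,y}\big)^2dy\Big)^{1/2}.\label{sc2}
\end{align}
\end{lemma}

\begin{proof}
Cut $\eta$ into $O(r^{-d})$ pieces, each of which is $Cr^d$ times a test function at scale $i$. If $|I|\le\ell_i^2$, this gives the factor $r^{-2\beta}$. Otherwise cut $I$ into $O(|I|/\ell_i^2)$ intervals of length comparable to $\ell_i^2$. On these the two exponents are equivalent, and we get the factor $(\ell_j^2/|I|)^\beta|I|/\ell_i^2\le Cr^{-2}$. This proves \eqref{sc1}. If the pieces are summed by the Cauchy-Schwarz inequality, the factor becomes
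\[
Cr^{d/2-2\gamma'}\max(1,|I|/\ell_i^2)^{1/2-\gamma'}\le Cr^{1/6},
\]
which proves \eqref{sc2}.
\end{proof}

A \emph{functional at scale $j$} is a map $A$ from $B_j=\{\|\varphi\|_j<\rho\}$ to stresses, all of whose pairings with test functions are holomorphic. We put
\[
N^\beta_{j,z}(A)=\sup_{\varphi\in B_j}[A[\varphi]]^\beta_{j,z},\qquad
\|A\|^\beta_{j,z}=N^\beta_{j,z}(A)+\rho\sup_{\varphi\in B_j,\ \psi}\frac{[DA[\varphi]\psi]^\beta_{j,z}}{\|\psi\|_{j,z}},
\]
and $\|A\|_j^\beta=\sup_z\|A\|^\beta_{j,z}$. The second term measures locality. When $\|A\|^\beta_j<\infty$, it allows us to apply $DA[\varphi]$ to fields of polynomial growth. A functional at one scale is, by restriction, a functional at all coarser scales.

\begin{lemma}\label{local}
For $i<j$ and $r=\ell_i/\ell_j$,
\[
\|A\|^\beta_{j,z}\le C\sup_{\|\varphi\|_j<2\rho}[A[\varphi]]^\beta_{j,z}+Cr\sup_{y\in Q_j^*(z)}\|A\|^\beta_{i,y}.
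\]
\end{lemma}

\begin{proof}
Split $\psi=\psi'+\psi''$ smoothly, with $\psi'$ supported within distance $16\ell_j$ of $z$ and $\psi''$ vanishing within distance $8\ell_j$. Since $\|\psi'\|_j\le C\|\psi\|_{j,z}$, Cauchy's estimate bounds the contribution of $\psi'$ by the first term. For $y\in Q_j^*(z)$,
\[
\|\psi''\|_{i,y}\le C\sup_{D\ge1}e^{\sqrt D-\sqrt{D/r}}\,\|\psi\|_{j,z}\le Cr^3\|\psi\|_{j,z}.
\]
By \eqref{sc1} the contribution of $\psi''$ is bounded by the second term.
\end{proof}

The next lemma says that, up to a contraction, only finitely many test configurations survive a change of scale.

\begin{lemma}\label{net}
For $j\ge1$ and each $z$ there is a set $\mathcal N_z$ of at most $C_L$ pairs $(\varphi,\eta)$ with $\varphi\in B_j$, such that for every $A$
\[
\|A\|^\beta_{j+1,z}\le CL^{-1/5}\sup_{y\in Q^*_{j+1}(z)}\|A\|^\beta_{j,y}
+C\max_{(\varphi,\eta)\in\mathcal N_z}\sup_I\Big(\frac{\ell_{j+1}^2}{|I|}\Big)^\beta|\langle A[\varphi];I,\eta\rangle_{j+1,z}| .
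\]
\end{lemma}

\begin{proof}
Rescale so that $\ell_j=1$. By Lemma \ref{local} it suffices to bound $[A[\varphi]]^\beta_{j+1,z}$ for $\|\varphi\|_{j+1}<2\rho$. By the Arzel\`a-Ascoli theorem this ball contains a finite set such that each $\varphi$ has an approximation $\varphi'$ in it with $|\varphi-\varphi'|+|\nabla(\varphi-\varphi')|\le\rho L^{-3}$ within distance $16L$ of $z$. The second derivatives of both fields are $O(\rho L^{-3})$, and their H\"older seminorms are $O(\rho L^{-1-2\gamma})$. More distant points are suppressed by the weight. Hence
\[
\|\varphi-\varphi'\|_{j,y}\le C\rho L^{-1-2\gamma},\qquad y\in Q_{j+1}^*(z).
\]
By \eqref{sc1}, replacing $\varphi$ by $\varphi'$ costs the factor $CL^{2-1-2\gamma}=CL^{-1/5}$. Similarly each $\eta$ is within $L^{-3}$ in $C^2$ of an element $\eta'$ of a finite set. The pieces of $\eta-\eta'$ in the proof of Lemma \ref{scale} then carry an extra factor $CL^{-3}$, so this replacement costs $CL^{-1}$.
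\end{proof}

We call $A$ \emph{symmetric} if $A[0]=0$, if $A$ commutes with spatial translations, and if it commutes with the reflection $\varphi\mapsto-\varphi(t,-x)$, $F\mapsto F(t,-x)$. In that case
\begin{equation}\label{parity}
DA[0]\psi=0\quad\text{whenever $\psi$ is independent of $x$},
\end{equation}
because the left side is independent of $x$ and equal to its own negative. If $A$ also commutes with time translations, we call it \emph{stationary}. For a matrix $S$ and vectors $e,e'$, the stresses
\[
\theta_1S=DA[0](Sx),\qquad\theta_2(e,e')=\tfrac12D^2A[0](e,e')
\]
are then constant. We call $\theta(A)=(\theta_1,\theta_2)$ the \emph{couplings} of $A$, and we put
\[
\cL_\theta[\varphi]=\theta_1\nabla\varphi+\theta_2(\varphi,\varphi).
\]

\begin{lemma}\label{marg}
Let $A$ be symmetric, $1\le i<j$ and $r=\ell_i/\ell_j$.
\begin{itemize}
\item[(a)] $\|A\|_j^{\gamma'}\le C(\|A\|^\gamma_i+r^{2/3}\|A\|_i^{\gamma'})$.
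\item[(b)] If $DA[0](Sx)=0$ and $D^2A[0](e,e)=0$ for all $S,e$, then $\|A\|_j^\beta\le Cr\|A\|_i^\beta$.
\item[(c)] If $A$ is stationary, then $\rho|\theta_1|+\rho^2|\theta_2|\le C\|A\|^\gamma_i$ and $\|A-\cL_{\theta(A)}\|^\gamma_j\le Cr\|A\|^\gamma_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\|\varphi\|_j<2\rho$ and $y=(s,x_y)$. Then $\|\varphi\|_i\le2\rho r$, and since $\gamma\ge1/2$,
\[
\|\varphi-\varphi(y)\|_{i,y}\le C\rho r^2,\qquad
\|\varphi-\varphi(\cdot,x_y)-\nabla\varphi(y)(x-x_y)\|_{i,y}\le C\rho r^3 .
\]
Expand $A$ at $0$ to second order. Using \eqref{parity} and Cauchy's estimates for $A$ and $DA$, we get
\begin{equation}\label{taylor}
A[\varphi]=DA[0]\big(\nabla\varphi(y)(x-x_y)\big)+\tfrac12D^2A[0](\varphi(y),\varphi(y))+A',
\end{equation}
with $[A']^\beta_{i,y}\le Cr^3\|A\|^\beta_i$. The two main terms have norm at most $Cr^2\|A\|_i^\beta$. Now \eqref{sc1} and Lemma \ref{local} give (a) and (b). The first bound in (c) follows from the definitions, and the second is (b) applied to $A-\cL_{\theta(A)}$.
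\end{proof}

\subsection{The effective stress}

Write
\[
\cK F(t)=-\int_{-\infty}^te^{(t-s)\Delta}P\dv F(s)\,ds .
\]
Let $\chi$ be a radial function of Gevrey class $3/2$, equal to $1$ for $|k|\le1/2$ and to $0$ for $|k|\ge1$. Put
\[
K_0=(1-\chi(\ell_1D))\cK,\qquad K_j=(\chi(\ell_jD)-\chi(\ell_{j+1}D))\cK,\qquad K_{\ge j}=\chi(\ell_jD)\cK\quad(j\ge1).
\]
The operator $K_{\ge j}$ is only applied to periodic fields. Each $K_j$ is causal, annihilates fields independent of $x$, and satisfies
\begin{equation}\label{kernel}
\|K_jF\|_{j,z}\le C_L\sup_yw_j(z,y)^{-1}[F]^\gamma_{j,y}.
\end{equation}
Indeed, for $j\ge1$ and in units $\ell_j=1$, the kernel $k(s,x)$ of $K_j$ and its derivatives are $O(e^{-c_L(s+|x|^{2/3})})$ for $s>0$. The bound then follows from
\[
K_jF(t)=-\int_0^\infty\partial_sk(s)*\int_{t-s}^tF\,ds .
\]
For $j=0$ one sums the weighted $L^1$ norms of the dyadic pieces of the kernel. In the same way $\|K_{\ge J}F\|_J\le C_L\sup_y[F]^\gamma_{J,y}$.

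Extend $\xi|_{[0,T+1)}$ periodically in time. Let $X^{\st}$ be the time-periodic solution of
\[
(\partial_t-\Delta)X^{\st}=g|\nabla|^{(4-d)/2}f(\eps D)P\xi .
\]
Let $X_j^{\st}$ be its part with space-time frequencies in $\ell_{j+1}^{-1}<|\omega|^{1/2}+|k|\le\ell_j^{-1}$. The upper bound is dropped for $j=0$ and the lower bound for $j=J$. These Gaussian fields are independent. Let $\Pi_j$ be the projection on the corresponding shells of $|k|$ alone, and put
\[
X_j^{\iv}=X_j^{\st}-e^{|t|\Delta}\Pi_jX^{\st}(0).
\]
On $[0,T]$ the sum $X^{\iv}=\sum_jX_j^{\iv}$ is the solution of the linear equation with zero initial value.

We treat two models at once. The \emph{initial value model} has noise $X_j^{\iv}$ and $F_0[\varphi]=1_{[0,T]}\varphi\otimes\varphi$. The \emph{stationary model} has noise $X_j^{\st}$ and $F_0[\varphi]=\varphi\otimes\varphi$. In both, $\|F_0\|^\beta_j\le C_0\rho^2$ for all $j$, with an absolute constant $C_0$. We set
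\[
\delta=4C_0\rho^2 .
\]

We need two facts about the noise. First, a variance computation and Kolmogorov's criterion show that $|X_j|_{j,z}$ has Gaussian tails on the scale $C_Lg$. For $X_j^{\iv}-X_j^{\st}$ the scale is $C_Lge^{-c|t|/\ell_{j+1}^2}$. A union bound therefore gives, for $\sigma_0$ small,
\begin{equation}\label{noise1}
\Pb(\|X_j\|_j>\delta)\le\eps^{21}.
\end{equation}
Second, let $\mathbb D$ be one space-time period in the stationary model, and $\mathbb D=\R\times\T^d$ in the other. Shifting $\xi$ by $h\in L^2$ changes $X_j$ by a field $W_j$ with $\|W_j\|_{L^2(\mathbb D)}\le C_Lg\ell_j^{d/2}\|h\|_{L^2}$. The same bound holds for $\ell_j^2\partial_tW_j$, and $W_j$ has spatial frequencies at most $C/\ell_j$. By Sobolev's inequality on cells,
\begin{equation}\label{noise2}
\ell_j^{-d-2}\int_{\mathbb D}\|W_j\|_{j,z}^2\,dz\le C_Lg^2\|h\|^2_{L^2}.
\end{equation}

We now define one step of the renormalisation group. Let $\|F\|^\beta_j<2\delta$, $\|W\|_j<2\delta$ and $\|\varphi\|_j<\rho/2$. By \eqref{kernel} the equation
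\begin{equation}\label{step}
Y=W+K_jF[\varphi+Y]
\end{equation}
is a contraction on $\{\|Y\|_j\le\rho/4\}$, with constant $C_L\rho$. Its solution is holomorphic in $(F,W,\varphi)$ and satisfies $\|Y\|_j\le C_L\delta$. Put
\[
\cR_j(F,W)[\varphi]=F[\varphi+Y]-F[\varphi].
\]
Adding to $F$ a fixed function of $t$ does not change $\cR_j$. For a direction $e=(A,W')$ write
\[
\langle e\rangle_z=\sup_y(1+|z-y|/\ell_j)^{-1}\big(\|A\|^\beta_{j,y}+|W'|_{j,y}\big).
\]

\begin{lemma}\label{onestep}
\begin{itemize}
\item[(a)] $\|\cR_j(F,W)\|^\beta_{j+1}\le C_L\rho\delta$.
\item[(b)] For two pairs as above and $\|\varphi\|_j<\rho/2$,
\[
[\cR_j(F,W)[\varphi]-\cR_j(F',W')[\varphi]]^\beta_{j,z}\le C_L\rho\Big(\sup_y\frac{N^\beta_{j,y}(F-F')}{w_j(z,y)}+\|W-W'\|_{j,z}\Big).
\]
\item[(c)] If $\|F\|_j^\beta,\|W\|_j\le\delta$ and $1\le m\le3$, then
\[
\|D^m\cR_j(F,W)(e_1,\dots,e_m)\|^\beta_{j+1,z}\le C_L\rho\,\delta^{1-m}\prod_{i=1}^m\langle e_i\rangle_z .
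\]
\end{itemize}
\end{lemma}

\begin{proof}
The weight is submultiplicative, so $K_jDF[\cdot]$ has norm at most $C_L\rho$ for $\|\cdot\|_{j,z}$. Differentiate \eqref{step} in a direction $(A,W')$. The variation $Y'$ of $Y$ satisfies
\[
\|Y'\|_{j,z}\le C_L\Big(\sup_yw_j(z,y)^{-1}N^\beta_{j,y}(A)+\|W'\|_{j,z}\Big).
\]
The variation of $\cR_j[\varphi]$ is $A[\varphi+Y]-A[\varphi]+DF[\varphi+Y]Y'$. By Cauchy's estimate the first difference has local norm at most $C\rho^{-1}\|Y\|_jN^\beta_{j,z}(A)$. This gives the infinitesimal form of (b), and (b) follows by convexity.

The derivative in $\varphi$ in the direction $\psi$ is
\[
(DF[\varphi+Y]-DF[\varphi])\psi+DF[\varphi+Y]\,(D_\varphi Y\,\psi),\qquad\|D_\varphi Y\,\psi\|_{j,z}\le C_L\rho\|\psi\|_{j,z}.
\]
Cauchy's estimate for $DF$ therefore gives
\begin{equation}\label{dphi}
[\cR_j[\varphi]]^\beta_{j,z}\le C_L\rho\delta,\qquad\rho\,[D\cR_j[\varphi]\psi]^\beta_{j,z}\le C_L\rho\delta\,\|\psi\|_{j,z}.
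\end{equation}
Together with \eqref{sc1} this proves (a).

For (c), fix $y\in Q^*_{j+1}(z)$ and $\varphi\in B_{j+1}$. Decompose each $e_i$ into pieces supported at distance about $2^n\ell_j$ from $y$, $n\ge0$. For a functional this means multiplying its output by a cut-off. Do the same with $\psi$ if the $\varphi$-derivative is being estimated. The $n$th piece of $e_i$ has global norm at most $C_L2^n\langle e_i\rangle_z$. The $n$th piece of $\psi$ has global norm at most $Ce^{C(2^n/L)^{1/2}}\|\psi\|_{j+1,z}$.

In each term of the multilinear expansion, apply (b) or \eqref{dphi} to the most distant piece. If its index is $n$, this gains $e^{-c2^{n/2}}$. Treat the other pieces by Cauchy's estimate, with radius $\delta/4$ for the $e_i$ and $\rho/4$ for $\psi$. For $L$ large the resulting series converges, and \eqref{sc1} completes the proof.
\end{proof}

We define decreasing events $\cG_j$, and functionals $F_j$ on them, by induction. Let $\cG_0$ be the whole probability space, and write
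\[
\bar F_j=\E[F_j\mid\cG_j],\qquad\tilde F_j=F_j-\bar F_j .
\]
Then put
\begin{equation}\label{rg}
\begin{aligned}
\cG_{j+1}&=\cG_j\cap\{\|X_j\|_j\le\delta\}\cap\{\|\tilde F_j\|^{\gamma'}_{j+1}\le\delta/4\},\\
F_{j+1}&=F_j+\cR_j(F_j,X_j)-a_j(t).
\end{aligned}
\end{equation}
The deterministic function $a_j$ is chosen so that $\bar F_{j+1}[0]=0$. This is possible because the law of the noise and the events $\cG_j$ are invariant under spatial translations. They are also invariant under the reflection, so $\bar F_j$ is symmetric. In the stationary model $\bar F_j$ is stationary. In the initial value model the output of $F_j$ vanishes for $t\notin[0,T]$. All $F_j$ are causal.

\subsection{Uniform estimates}

We shall also need the stationary model with the noises $X_j$, $j\ge j_0$, replaced by zero. For the two original models we set $j_0=\infty$. Let
\[
s_j=g\sum_{i<\min(j,j_0)}2^{i-j}\le g .
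\]

\begin{proposition}\label{unif}
For $\eps$ small and $j\le J$ we have $\Pb(\cG_j^c)\le j\eps^{20}$, and the following hold.
\begin{itemize}
\item[(a)] $\|\bar F_j\|_j^{\gamma'}\le\delta/2$, and $\|\tilde F_j\|_j^{\gamma'}\le\delta/2$ on $\cG_j$.
\item[(b)] For $j\le n\le J$ with $n\ge1$, and for fixed $\varphi\in B_j$, $I$ and $\eta$, the variable $1_{\cG_j}\langle\tilde F_j[\varphi];I,\eta\rangle_{n,z}$ has Gaussian tails on a scale $\lesssim s_j(\ell_j/\ell_n)^{1/6}(|I|/\ell_n^2)^{\gamma'}$.
\item[(c)] For every $q<\infty$, $\ \sup_z\big\|1_{\cG_j}\|\tilde F_j\|^\gamma_{j,z}\big\|_{L^q}\lesssim s_j+\eps^8$.
\item[(d)] For $j<J$ we have $\bar F_{j+1}=\bar F_j+H_j+E_j$, where $H_j=\cR_j(\bar F_j,0)$ satisfies the hypothesis of Lemma \ref{marg}(b), and $\|E_j\|^\gamma_{j+1}\lesssim g^2$.
\end{itemize}
\end{proposition}

\begin{proof}
The case $j=0$ is trivial since $\tilde F_0=0$. Assume the bounds up to index $j$. We prove (b) and (d) at $j$, and the other claims at $j+1$. Write $\E'=\E[\,\cdot\mid\cG_{j+1}]$.

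\emph{Step 1: sensitivity to the noise.} Take two noises in $\cG_j$ that differ by $h\in L^2$, with functionals $F_i$ and $F_i'$. For $i\le j$ put
\[
S_i^2=\ell_i^{-d-2}\int_{\mathbb D}N^{\gamma'}_{i,z}(F_i-F_i')^2\,dz .
\]
The square of the weighted supremum in Lemma \ref{onestep}(b) has integral at most $C\ell_i^{d+2}S_i^2$. Hence \eqref{sc2}, Lemma \ref{onestep}(b) and \eqref{noise2} give
\[
S_{i+1}\le(CL^{-1/6}+C_L\rho)S_i+C_Lg1_{i<j_0}\|h\|_{L^2}.
\]
We choose $L$ and $\rho$ so that the first coefficient is at most $1/2$. Since $S_0=0$, we get $S_j\le C_Ls_j\|h\|_{L^2}$.

By \eqref{sc2}, $\langle F_j[\varphi];I,\eta\rangle_{n,z}$ is therefore Lipschitz on $\cG_j$ in Cameron-Martin directions, with a constant $\lambda$ of the size stated in (b). Borell's inequality \cite{Bor75} says that a set of Gaussian measure at least $1/4$, enlarged by the Cameron-Martin ball of radius $a$, has measure at least $1-Ce^{-ca^2}$. Apply it to the subsets of $\cG_j$ on which a real component of our variable lies below, or above, its conditional median. We find that on $\cG_j$ the variable deviates from this median by more than $a\lambda$ with probability at most $Ce^{-ca^2}$. This proves (b).

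\emph{Step 2: no large fields.} Apply Lemma \ref{net} to $\tilde F_j$ with $\beta=\gamma'$, at the points of a lattice. The first term is at most $CL^{-1/5}\delta$. For the second, note that $F_j[\varphi]$ equals, up to a deterministic function of $t$, the value of $F_0$ at a field in $B_0$. Thus $|\tilde F_j[\varphi]|\le C\eps^{-2}$ pointwise, and intervals shorter than $\eps^{10}$ contribute $O(\eps^{4/3})$. It therefore suffices to consider intervals with endpoints in $\eps^{10}\mathbb Z$.

This leaves at most $\eps^{-30}$ scalar variables. By (b), each exceeds $c\delta$ with probability at most $C\exp(-c\delta^2/(C_Lg^2))$. This is less than $\eps^{52}$ if $\sigma_0$ is small. With \eqref{noise1} we obtain $\Pb(\cG_j\setminus\cG_{j+1})\le\eps^{20}$.

Consequently $\E'\tilde F_j$ and $\E'X_j$ are $O(\eps^8)$ in all our norms. Now
\begin{equation}\label{fluct}
\tilde F_{j+1}=\tilde F_j-\E'\tilde F_j+\cR_j(F_j,X_j)-\E'\cR_j(F_j,X_j).
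\end{equation}
On $\cG_{j+1}$ this has norm at most $\delta/4+O(\eps^8)+C_L\rho\delta\le\delta/2$.

\emph{Step 3: the typical size.} Let $q\ge60$, so that $(d+2)/q\le1/10$, and denote the left side of (c) by $m_j$. By (b) and Kolmogorov's criterion, the last term of Lemma \ref{net} with $\beta=\gamma$ has $L^q$ norm $\lesssim s_j$. Here we use $\gamma<\gamma'$. The supremum in the first term costs $CL^{1/10}$ in $L^q$.

Let $e_j=(\tilde F_j,X_j)$. Summing $q$th powers over a lattice gives
\[
\|1_{\cG_j}\langle e_j\rangle_z\|_{L^q}\le Cm_j+C_{L,q}\,g1_{j<j_0}.
\]
By Lemma \ref{onestep}(c), $\|\cR_j(F_j,X_j)-H_j\|^\gamma_{j+1,z}\le C_L\rho\langle e_j\rangle_z$. So \eqref{fluct} yields
\[
m_{j+1}\le(CL^{-1/10}+C_L\rho)m_j+C_{L,q}(s_j+g1_{j<j_0}+\eps^8).
\]
The first coefficient can be made less than $1/4$ for all $q\geq60$, and (c) follows.

\emph{Step 4: the mean.} By \eqref{rg},
\begin{equation}\label{loop}
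E_j=\E'\big[\cR_j(\bar F_j+\tilde F_j,X_j)-\cR_j(\bar F_j,0)\big]+\E'\tilde F_j-a_j .
\end{equation}
The term $a_j$ only removes the value at $\varphi=0$. In the Taylor expansion of the bracket in $e_j$, the linear term has mean $O(\eps^8)$. By Lemma \ref{onestep}(c) the remainder is $\lesssim\E'\langle e_j\rangle_z^2\lesssim g^2$. Hence $\|E_j\|^\gamma_{j+1}\lesssim g^2$. Lemma \ref{onestep}(a) also gives $\|H_j\|^{\gamma'}_{j+1}+\|E_j\|_{j+1}^{\gamma'}\le C_L\rho\delta$.

If $\varphi$ is independent of $x$, so is $\bar F_j[\varphi]$. Then $Y=0$ in \eqref{step}, and $H_j[\varphi]=0$. By \eqref{parity}, $D\bar F_j[0](Sx)$ is also independent of $x$, so $DH_j[0](Sx)=0$. This proves (d).

Finally we sum the increments, using Lemma \ref{marg}(b) for the $H_i$ and Lemma \ref{marg}(a) for the $E_i$:
\begin{equation}\label{meanbound}
\|\bar F_{j+1}\|^{\gamma'}_{j+1}\le C_0\rho^2+C_L\rho\delta+C\sum_{i\le j}\|E_i\|_{i+1}^\gamma .
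\end{equation}
The last sum is $\lesssim Jg^2\lesssim\sigma^2$. So the right side is at most $\delta/2$ if $\rho$, and then $\sigma_0$, are small.
\end{proof}

\section{Renormalisation and the limit}

From now on we work on the event $\cG_J$, or on the intersection of these events for the models involved. Its complement has probability at most $\eps^{19}$. We write $O(a)$ for a random quantity all of whose moments on this event are $\lesssim a$. For functionals this refers to the local norms with exponent $\gamma$, uniformly in $z$. Constants may now depend on $T$ and on the data.

\subsection{Renormalisation of the viscosity}

In this subsection we consider the stationary model and its couplings $\theta_j=\theta(\bar F_j)$. We identify two couplings if the corresponding stresses $\cL_\theta[\varphi]$ differ by a scalar multiple of the identity matrix for all divergence free $\varphi$. The couplings of the N-S equation with viscosity $\nu$ are
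\[
\theta^\nu:\qquad\theta_1S=-(\nu-1)(S+S^{T}),\qquad\theta_2(e,e)=e\otimes e .
\]

\begin{proposition}\label{flow}
For each fixed $m$ we have $\theta_{J-m}\to\theta^\nu$ as $\eps\to0$, with $\nu^3=1+c_d\sigma^2$.
\end{proposition}

\begin{proof}
We have $\theta_0=\theta^1$ and $\theta_{j+1}-\theta_j=\theta(E_j)=O(g^2)$. So all $\theta_j$ lie within $O(\sigma^2)$ of $\theta^1$. Fix a large integer $M$.

\emph{Step 1: the increments to second order.} Consider the linear maps
\[
\Lambda_j(A,W)=A+D\cR_j(\bar F_j,0)(A,W).
\]
By \eqref{fluct} and Lemma \ref{onestep}(c), $\tilde F_{j+1}=\Lambda_j(\tilde F_j,X_j)+O(g^2)$. Iterating $M$ times gives
\[
\tilde F_j=A_j^{\rm old}+\sum_{i=j-M}^{j-1}A_j^{(i)}+O_M(g^2).
\]
Here $A_j^{(i)}$ is the image of $X_i$, and $A_j^{\rm old}$ the image of $\tilde F_{j-M}$, under the successive maps $\Lambda$.

The same expansion holds for the model with $j_0=j-M$. That model has the same $F_{j-M}$, and by Proposition \ref{unif}(d) its means differ from ours by $O_M(g^2)$ up to step $j$. Its fluctuation at step $j$ is therefore $A_j^{\rm old}+O_M(g^2)$. Proposition \ref{unif}(c) for that model gives
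\[
A_j^{\rm old}=O(2^{-M}g)+O_M(g^2).
\]

Now expand \eqref{loop} to second order. The $X_i$ are independent and centred, so the cross terms vanish. For $j\ge M$ we obtain
\begin{equation}\label{incr}
\theta_{j+1}-\theta_j=\sum_{i=j-M}^jb_{ij}+O(2^{-M}g^2)+O_M(g^3).
\end{equation}
Here $b_{ij}=O_M(g^2)$ denotes the couplings of $\frac12\E\,D^2\cR_j(\bar F_j,0)(e,e)$, with $e=(A_j^{(i)},0)$ for $i<j$ and $e=(0,X_j)$ for $i=j$. Values at $\varphi=0$ are always discarded.

\emph{Step 2: the contribution of one shell.} Let $2\le i<J-M$, and let $G$ be a stationary functional at scale $i-1$. Perform the steps $i-1,\dots,i+M$ starting from $G$, with $X_i$ as the only noise. The result is $G[\varphi+Y]$, where
\begin{equation}\label{shell}
Y=X_i+\big(\chi(\ell_{i-1}D)-\chi(\ell_{i+M+1}D)\big)\cK\,G[\varphi+Y].
\end{equation}
Let $\mathfrak b_i^M(G)$ denote the couplings of the mean of the term of degree two in $X_i$ in its Taylor expansion. A noiseless step never changes the couplings of a stationary functional, by Step 4 of Proposition \ref{unif}. The chain rule therefore gives
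\[
\sum_{j=i}^{i+M}b_{ij}=\mathfrak b_i^M(\bar F_{i-1})+O_M(g^4).
\]
The error comes from replacing the base points $\bar F_j$ by the noiseless trajectory of $\bar F_{i-1}$, which is within $O_M(g^2)$ of them.

The quantity $\mathfrak b_i^M(G)$ involves only Taylor coefficients of $G$ at $0$, evaluated on polynomials times plane waves. All wave vectors that occur are sums of at most two wave vectors of $X_i$, so they have length at most $2/\ell_i$. The operators $K_n$ with $n\le i-2$ annihilate such fields. Hence the Taylor coefficients of $H_n$, $n\le i-2$, vanish on them, and
\[
\mathfrak b_i^M(\bar F_{i-1})=\mathfrak b_i^M(G_i),\qquad G_i=F_0+\sum_{n\le i-2}E_n .
\]
By Lemma \ref{marg}(c), $\|G_i-\cL_{\theta_{i-1}}\|^\gamma_{i-1}\lesssim g^2$. As in \eqref{meanbound}, the noiseless trajectories starting from the segment between these two functionals have norm at most $\delta$. Lemma \ref{onestep}(c) then gives
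\[
\sum_{j=i}^{i+M}b_{ij}=\mathfrak b_i^M(\cL_{\theta_{i-1}})+O_M(g^4).
\]

\emph{Step 3: the flow equation.} Sum \eqref{incr} and apply Lemma \ref{oneloop} of the Appendix. Any bounded number of indices near $0$, $j$ and $J$ contributes $O_M(g^2)$ and can be ignored. Letting $\eps\to0$ and then $M\to\infty$, we get, uniformly in $j\le J$,
\[
\theta_j=\theta^1+g^2\log L\sum_{i<j}\mathcal V(\theta_i)+o(1),
\]
with a smooth vector field $\mathcal V$. By Gronwall's lemma, $\theta_{J-m}$ converges to the value at $s=\sigma^2$ of the solution of $\dot\theta=\mathcal V(\theta)$, $\theta(0)=\theta^1$. By Lemma \ref{oneloop} this solution is $\theta^{\nu(s)}$, where $3\nu^2\dot\nu=c_d$.
\end{proof}

Away from the ends of the time interval the two models have nearly the same mean.

\begin{lemma}\label{compare}
For $z=(t,x)$ let $\tau_j=\ell_j^{-2}\operatorname{dist}(t,\R\setminus[0,T])$. Then
\[
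N^\gamma_{j,z}(\bar F_j^{\iv}-\bar F_j^{\st})\lesssim(1+\tau_j)^{-2}+\eps .
\]
\end{lemma}

\begin{proof}
Let $d_j(t)$ be the $L^{60}$ norm, on the good event, of $N^\gamma_{j,z}(F_j^{\iv}-F_j^{\st})$. We show by induction that
\[
d_j\le H(1+\tau_j)^{-2}+L^{3j}\eps^7
\]
for a fixed $H$. This is clear for $j=0$. If $\tau_{j+1}\le8$, it holds at step $j+1$ by Proposition \ref{unif}(a).

If $\tau_{j+1}>8$, then $\tau_j\ge L^2\tau_{j+1}/2$ on $Q^*_{j+1}(z)$. We use \eqref{rg}, Lemma \ref{onestep}(b), \eqref{sc1} and the decay of $X_j^{\iv}-X_j^{\st}$. The difference of the functions $a_j$ is a mean of the same quantities, up to $O(\eps^8)$. We obtain
\[
d_{j+1}\le CL^{2+1/10}(1+C_L\rho)\big(HL^{-4}\tau_{j+1}^{-2}+L^{3j}\eps^7\big)+C_L\tau_{j+1}^{-2}+O(\eps^8).
\]
This closes the induction for $L$ and $H$ large. Since $L^{3j}\le\eps^{-3}$, taking means proves the lemma.
\end{proof}

\subsection{N-S equation}

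We now prove Theorem \ref{main}. Unless marked otherwise, $F_j$ and $X_j$ refer to the initial value model. Let $U=e^{|t|\Delta}u_\eps(0)$ and $X_{\ge j}=\sum_{i\ge j}X_i$. Fix $\ell_*\in(0,1]$, independent of $\eps$, and let $n$ be the largest index with $\ell_n\le\ell_*$.

Fix a small $\kappa>0$ and put
\[
R=\max_{j\le J}\ell_j^\kappa\big(\|X_j\|_j+\|\tilde F_j\|_j^\gamma\big).
\]
By Proposition \ref{unif}(c) with $q$ large, and a sum over cells, $R=O(g)$.

\medskip\noindent\textbf{Reconstruction of the solution.}
Suppose that $\tau\in[0,T]$, and that a real, spatially periodic field $\varphi_n$ with $\|\varphi_n\|_n\le\rho/2$ solves
\begin{equation}\label{eff}
\varphi_n=X_{\ge n}+U+K_{\ge n}1_{[0,\tau]}F_n[\varphi_n].
\end{equation}
For $j<n$ define $\varphi_j=\varphi_{j+1}+Y_j$ by solving $Y_j=X_j+K_j1_{[0,\tau]}F_j[\varphi_j]$ as in \eqref{step}. By \eqref{rg} and causality, the stresses $F_j[\varphi_j]$ agree on $[0,\tau]$ up to functions of $t$. Hence $u=\varphi_0$ is a bounded solution of
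\[
u=X^{\iv}+U+\cK1_{[0,\tau]}(u\otimes u).
\]
So $u_\eps$ exists on $[0,\tau]$ and equals $u$ there.

We have $\|Y_j\|_j\le C_LR\ell_j^{-\kappa}+C_L\rho\|\varphi_j\|_j$ and $\|\varphi_j\|_j\le L^{-1}\|\varphi_{j+1}\|_{j+1}+\|Y_j\|_j$. For $\rho$ small these give
\begin{equation}\label{down}
\|\varphi_j\|_j\lesssim\ell_j^{9/10}\|\varphi_n\|_n+R\ell_j^{-\kappa}.
\end{equation}
The term $K_j1_{[0,\tau]}F_j[\varphi_j]$ has frequencies at least $c/\ell_{j+1}$ and supremum $\lesssim\ell_j^{-1}(\|\varphi_j\|_j+R\ell_j^{-\kappa})$. Therefore
\begin{equation}\label{tight}
\sup_t\|u-X^{\iv}-U\|_{\cC^{-1-2\kappa}}\lesssim\|\varphi_n\|_n+R .
\end{equation}
Each Fourier coefficient of $u-X^{\iv}-U$ can be computed from $F_n[\varphi_n]$. It is therefore bounded in $C^\gamma$ by $C_k(\|\varphi_n\|_n+R)$, and in $C^{\gamma'}$ by $C_k$. With \eqref{tight} this gives compactness in $C([0,T];\cC^{-1-3\kappa})$.

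\medskip\noindent\textbf{The stress at large scales.}
Fix $k\in\mathbb Z^d\setminus\{0\}$ and $\zeta\in C_c^\infty((0,\tau))$, and write $\langle F\rangle=\int\!\!\int F\zeta e^{-ik\cdot x}$. By \eqref{sc1}, $|\langle F\rangle|$ is bounded by a constant times $\ell_j^{-2}\sup[F]^\gamma_{j,y}$, where $y$ runs over a neighbourhood of the support of $\zeta$. Let $j=J-m$. We shall let $\eps\to0$ first and $m\to\infty$ afterwards. We have
\begin{equation}\label{split}
\langle u\otimes u\rangle=\langle\tilde F_j[\varphi_j]\rangle+\langle(\bar F_j^{\iv}-\bar F_j^{\st})[\varphi_j]\rangle+\langle\bar F_j^{\st}[\varphi_j]\rangle .
\end{equation}
By Lemma \ref{compare} and the Schwarz lemma, the middle term is $\lesssim(\ell_j^2+\eps\ell_j^{-2})\|\varphi_j\|_j$.

By translation invariance, the linear part of the last term depends only on the $k$th Fourier coefficient $f_j$ of $\varphi_j$. Apply \eqref{parity} and the locality bound to $f_j(t)e^{ik\cdot x}$, as in the proof of Lemma \ref{marg}. This gives
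\begin{equation}\label{linear}
\big|\big\langle D\bar F^{\st}_j[0]\varphi_j-(\theta_j)_1\nabla\varphi_j\big\rangle\big|
\lesssim\ell_j\|f_j\|_\infty+\ell_j^{2\gamma}[f_j]_\gamma\lesssim\ell_j^{1/2}\big(\|\varphi_n\|_n+O(g)\big).
\end{equation}
For the second inequality, note that for large $m$ the function $f_j$ is the $k$th coefficient of $u-X^{\iv}+X_{\ge j}$. The $k$th coefficient of $X_{\ge j}$ is an Ornstein-Uhlenbeck process with the time frequencies above about $\ell_j^{-2}$ removed, plus a Lipschitz term of size $O(g)$. Its $\gamma$-H\"older seminorm is $O(g\ell_j^{1-2\gamma-\kappa})$. It differs from the coefficient of $X^{\iv}$ by $O(g\ell_j^{1-\kappa})$.

\medskip\noindent\textbf{Proof of Theorem \ref{main}(ii).}
Take $\ell_*=1$, so that $n=J$, and $\tau=T$. With probability tending to one, $\|X_J+U\|_J\le\delta$. Then \eqref{eff} is a contraction, and its solution satisfies $\|\varphi_J\|_J\lesssim g+R$. By \eqref{down}, $\|\varphi_j\|_j=O(g\ell_j^{-\kappa})$. By \eqref{tight} and the bounds after it, $u_\eps/g$ is tight.

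In \eqref{split} we have $\tilde F_j[\varphi_j]=\tilde F_j[0]+O_m(g^2)$, and $\langle\tilde F_j[0]\rangle=O(g\ell_j^{1/6})$ by Proposition \ref{unif}(b). The nonlinear part of $\bar F^{\st}_j[\varphi_j]$ is $O_m(g^2)$. Together with \eqref{linear} and Proposition \ref{flow}, this shows that
\[
g^{-1}\big\langle u\otimes u+(\nu-1)(\nabla u+\nabla u^T)\big\rangle\to0
\]
in probability, modulo multiples of the identity matrix. Such multiples are annihilated by $P\dv$. Hence every joint limit in law of $(u_\eps/g,\xi)$ solves the linear equation in (ii). Its solution is a function of $\xi$, so the convergence holds in probability.\hfill$\Box$

\medskip\noindent\textbf{Proof of Theorem \ref{main}(i).}
Since $\bar u$ is smooth, the fields
\[
U+K_{\ge n}1_{[0,\tau]}\cL_{\theta^\nu}[\bar u],\qquad\tau\in[0,T],
\]
have norm at most $C(\bar u)\ell_n$ at scale $n$. Choose $\ell_*$ so that this is less than $\rho/8$. It suffices to prove almost sure convergence along a subsequence of any given sequence $\eps\to0$. We may therefore assume that the good event eventually occurs, that the countably many quantities $O(g)$ above tend to zero, and that $\ell_J$ converges.

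For $\tau=0$, equation \eqref{eff} has a solution of norm less than $\rho/4$. For any $F$,
\[
[1_{(\tau,\tau+h]}F]^\gamma_{n,z}\le(h/\ell_n^2)^{\gamma'-\gamma}[F]^{\gamma'}_{n,z}.
\]
By causality and the contraction principle, a solution of norm at most $\rho/4$ thus extends from $\tau$ to $\tau+h$, continuously in $h$, for $h$ up to a length independent of $\eps$. Let $\tau_\eps$ be the first $\tau$ at which the norm equals $\rho/4$, with $\tau_\eps=T$ if there is none. We use the solution with $\tau=\tau_\eps$, and pass to a subsequence with $\tau_\eps\to\tau_*$.

We first improve \eqref{down}. For $j\ge1$ let $\mu_j$ be the part of $\|\varphi_j\|_j$ with $|\alpha|\ge1$. By \eqref{parity},
\[
\|Y_j\|_j\le C_L\rho\mu_j+C_L\|\varphi_j\|_j^2+C_LR\ell_j^{-\kappa},\qquad\mu_j\le L^{-2}\mu_{j+1}+\|Y_j\|_j .
\]
Hence $\|Y_j\|_j\lesssim\ell_j^{9/5}+R\ell_j^{-\kappa}$. We write $\varphi_j=\varphi_n+\sum_{j\le i<n}Y_i$ and sum. For $j=J-m$ with $m$ fixed this gives, up to terms that vanish as $\eps\to0$,
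\[
\|\varphi_j\|_j\lesssim\ell_j^{9/10},\qquad\sup_y\|\varphi_j-\varphi_j(y)\|_{j,y}\lesssim\ell_j^{9/5}.
\]
Moreover, along a further subsequence, $u$ converges to a bounded continuous field $u_*$, and $\limsup_\eps\|\varphi_j-u_*\|_\infty\lesssim\ell_j^{4/5}$.

As in \eqref{taylor}, the nonlinear part of $\bar F_j^{\st}[\varphi_j]$ differs from $(\theta_j)_2(\varphi_j,\varphi_j)$ by $O(\ell_j^{27/10})$ in local norm. Its contribution to the error in \eqref{split} is therefore $O(\ell_j^{7/10})$. The first term of \eqref{split} tends to zero with $R$. By \eqref{linear} and Proposition \ref{flow}, $P\dv(u\otimes u)$ converges to $P\dv\cL_{\theta^\nu}[u_*]$ in the sense of distributions on $(0,\tau_*)$.

So $u_*$ is a bounded continuous solution of the N-S equation with viscosity $\nu$ and initial value $\bar u(0)$. It follows that $u_*=\bar u$ on $[0,\tau_*]$. The field $\varphi_n-X_{\ge n}-U$ has finitely many Fourier modes, each bounded in $C^{\gamma'}$. Hence $\varphi_n$ converges in $\|\cdot\|_n$ to $U+K_{\ge n}1_{[0,\tau_*]}\cL_{\theta^\nu}[\bar u]$, whose norm is less than $\rho/8$. Therefore $\tau_\eps=T$ for small $\eps$. The convergence in $C([0,T];\cC^{-1-3\kappa})$ follows from \eqref{tight}, and $\kappa$ was arbitrary.\hfill$\Box$

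\section{Appendix: the one-loop integral}

\begin{lemma}\label{oneloop}
There is a smooth vector field $\mathcal V$ near $\theta^1$ such that, uniformly in $\theta$,
\[
\lim_{M\to\infty}\ \limsup_{\min(i,J-i)\to\infty}\big|g^{-2}\mathfrak b^M_i(\cL_\theta)-\mathcal V(\theta)\log L\big|=0 .
\]
Moreover,
\[
\mathcal V(\theta^\nu)=\frac{c_d}{3\nu^2}\,\partial_\nu\theta^\nu,\qquad
c_d=\frac{3(d-1)}{4(d+2)}\,\frac{|\mathbb S^{d-1}|}{(2\pi)^d}.
\]
\end{lemma}

\begin{proof}
\emph{Reduction to an integral.} Write $K$ for the truncated kernel in \eqref{shell}, take $G=\cL_\theta$, and expand $Y=Y^0+Y^1+Y^2+\dots$ in powers of $X_i$. We need $\varphi=e$ to second order, and $\varphi=Sx$ with $\operatorname{tr}S=0$ to first order. To these orders $\cL_\theta[\varphi]$ is independent of $x$, so $Y^0=0$ and
\[
Y^1=X_i+K\big(\theta_1\nabla Y^1+2\theta_2(\varphi,Y^1)\big).
\]
By translation invariance and \eqref{parity}, $\E\,\theta_2(Y^1,Y^1)$ is independent of $x$ as well. Hence $\E Y^2=0$, and $\mathfrak b_i^M(\cL_\theta)$ consists of the couplings of $\E\,\theta_2(Y^1,Y^1)$. This depends only on the class of $\theta$, because $Y^1$ is divergence free.

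Decomposing $X_i$ into plane waves, we obtain a Riemann sum over the shell $\ell_{i+1}^{-1}<|\omega|^{1/2}+|k|\le\ell_i^{-1}$. After rescaling, the summand is bounded uniformly in $M$, since the symbol of $K$ and its first $k$-derivative are bounded on the shell. The sum converges to an integral as $J-i\to\infty$. The factor $f(\eps k)^2$ tends to $1$ as $i\to\infty$. The cut-off in $K$ equals $1$ outside a set whose measure vanishes as $M\to\infty$.

The limiting integrand is smooth in $\theta$, bounded on the shell, and parabolically homogeneous of degree $-(d+2)$. Its integral is thus proportional to $\log L$, which defines $\mathcal V$. The integral is the same over any fundamental domain of the dilation by $L$. We use the domain $1\le|k|<L$, $\omega\in\R$.

Now let $\theta=\theta^\nu$. Without cut-off, $Y^1$ solves the linearised N-S equation
\[
(\partial_t-\nu\Delta)Y^1+P(\varphi\cdot\nabla Y^1+Y^1\cdot\nabla\varphi)=g|\nabla|^{(4-d)/2}P\xi .
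\]
Put $n=k/|k|$, $N=n\otimes n$, $P=1-N$, $\lambda=\nu|k|^2$ and $\Gamma=(i\omega+\lambda)^{-1}$. For $\varphi=0$ the spectral density of $Y^1$ is $g^2|k|^{4-d}|\Gamma|^2P$.

\emph{The nonlinearity.} A constant $\varphi=e$ replaces $\omega$ by $\omega+e\cdot k$ in this density. The integral over $\omega\in\R$ is unchanged. So the second component of $\mathcal V(\theta^\nu)$ vanishes.

\emph{The viscosity.} Let $\varphi=Sx$. A plane wave $ve^{i(k\cdot x+\omega t)}$ with $n\cdot v=0$ produces, at first order in $S$ and at the origin, the response
\[
-\Gamma PSv-(S^Tk)\cdot\nabla_k(\Gamma P)\,v=-\Gamma(1-2N)Sv+2\lambda\Gamma^2(n\cdot Sn)v .
\]
We use
\[
\int|\Gamma|^2\Gamma\,\frac{d\omega}{2\pi}=\frac1{4\lambda^2},\qquad\int|\Gamma|^2\Gamma^2\,\frac{d\omega}{2\pi}=\frac1{8\lambda^3}.
\]
The first order change of $\E\,Y^1\otimes Y^1$ is then
\[
-\frac{g^2}{2\nu^2}\int_{1\le|k|<L}\operatorname{Sym}\big[(1-2N)SP-(n\cdot Sn)P\big]\frac{dk}{(2\pi)^d|k|^d}.
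\]
The bracket equals $S-SN-2NS+3(n\cdot Sn)N-(n\cdot Sn)\,\mathrm{Id}$. On the sphere, $N$ averages to $\mathrm{Id}/d$, the scalar $n\cdot Sn$ averages to $0$, and $(n\cdot Sn)N$ averages to $(S+S^T)/(d(d+2))$. The symmetrised average of the bracket is therefore
\[
\Big(1-\frac3d+\frac6{d(d+2)}\Big)\frac{S+S^T}2=\frac{d-1}{d+2}\,\frac{S+S^T}{2}.
\]
The change of the stress is thus
\[
-\frac{g^2\log L}{\nu^2}\,\frac{d-1}{4(d+2)}\,\frac{|\mathbb S^{d-1}|}{(2\pi)^d}\,(S+S^T),
\]
which proves the formula for $\mathcal V(\theta^\nu)$. Since $|\mathbb S^2|=4\pi$ and $|\mathbb S^3|=2\pi^2$, we recover the values of $c_3$ and $c_4$ given in the introduction. They agree with the formal computation in \cite{YO86}.
\end{proof}

\begin{thebibliography}{KRYZ25}
\small
\bibitem[ABK24]{ABK24} S. Armstrong, A. Bou-Rabee, T. Kuusi, Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift, preprint, 2024.
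\bibitem[Bor75]{Bor75} C. Borell, The Brunn-Minkowski inequality in Gauss space, Invent. Math. 30 (1975).
\bibitem[CD20]{CD20} S. Chatterjee, A. Dunlap, Constructing a solution of the $(2+1)$-dimensional KPZ equation, Ann. Probab. 48 (2020).
\bibitem[CET23]{CET23} G. Cannizzaro, D. Erhard, F. Toninelli, Weak coupling limit of the anisotropic KPZ equation, Duke Math. J. 172 (2023).
\bibitem[CGT24]{CGT24} G. Cannizzaro, M. Gubinelli, F. Toninelli, Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$, Comm. Math. Phys. 405 (2024).
\bibitem[CK24]{CK24} G. Cannizzaro, J. Kiedrowski, Stationary stochastic Navier-Stokes on the plane at and above criticality, Stoch. Partial Differ. Equ. Anal. Comput. 12 (2024).
\bibitem[CSZ20]{CSZ20} F. Caravenna, R. Sun, N. Zygouras, The two-dimensional KPZ equation in the entire subcritical regime, Ann. Probab. 48 (2020).
\bibitem[DD02]{DD02} G. Da Prato, A. Debussche, Two-dimensional Navier-Stokes equations driven by a space-time white noise, J. Funct. Anal. 196 (2002).
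\bibitem[DG22]{DG22} A. Dunlap, Y. Gu, A forward-backward SDE from the 2D nonlinear stochastic heat equation, Ann. Probab. 50 (2022).
\bibitem[DM79]{DM79} C. DeDominicis, P. C. Martin, Energy spectra of certain randomly-stirred fluids, Phys. Rev. A 19 (1979).
\bibitem[Duc25]{Duc25} P. Duch, Flow equation approach to singular stochastic PDEs, Probab. Math. Phys. 6 (2025).
\bibitem[FNS77]{FNS77} D. Forster, D. R. Nelson, M. J. Stephen, Large-distance and long-time properties of a randomly stirred fluid, Phys. Rev. A 16 (1977).
\bibitem[GIP15]{GIP15} M. Gubinelli, P. Imkeller, N. Perkowski, Paracontrolled distributions and singular PDEs, Forum Math. Pi 3 (2015).
\bibitem[GK85]{GK85} K. Gaw\k{e}dzki, A. Kupiainen, Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model, Comm. Math. Phys. 99 (1985).
\bibitem[GRZ23]{GRZ23} S. Gabriel, T. Rosati, N. Zygouras, The Allen-Cahn equation with weakly critical random initial datum, preprint, 2023.
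\bibitem[Hai14]{Hai14} M. Hairer, A theory of regularity structures, Invent. Math. 198 (2014).
\bibitem[HR24]{HR24} M. Hairer, T. Rosati, Global existence for perturbations of the 2D stochastic Navier-Stokes equations with space-time white noise, Ann. PDE 10 (2024).
\bibitem[HZ24]{HZ24} M. Hairer, W. Zhao, Ergodicity of 2D singular stochastic Navier-Stokes equations, arXiv:2411.03482.
\bibitem[HZZ23]{HZZ23} M. Hofmanov\'a, R. Zhu, X. Zhu, Global existence and non-uniqueness for 3D Navier-Stokes equations with space-time white noise, Arch. Ration. Mech. Anal. 247 (2023).
\bibitem[KRYZ25]{KRYZ25} S. Kotitsas, M. Romito, Z. Yang, X. Zhu, Gaussian fluctuations for the stochastic Landau-Lifshitz Navier-Stokes equation in two dimensions, preprint, 2025.
\bibitem[Kup16]{Kup16} A. Kupiainen, Renormalization group and stochastic PDEs, Ann. Henri Poincar\'e 17 (2016).
\bibitem[LOTT24]{LOTT24} P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, A diagram-free approach to the stochastic estimates in regularity structures, Invent. Math. 237 (2024).
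\bibitem[YO86]{YO86} V. Yakhot, S. A. Orszag, Renormalization group analysis of turbulence. I. Basic theory, J. Sci. Comput. 1 (1986).
\bibitem[ZZ15]{ZZ15} R. Zhu, X. Zhu, Three-dimensional Navier-Stokes equations driven by space-time white noise, J. Differential Equations 259 (2015); arXiv:1406.0047.
\end{thebibliography}

\end{document}
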